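\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\calclayout

\numberwithin{equation}{section}
\newtheorem{ithm}{Theorem}[section]
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bk}{\mathbf k}
\newcommand{\bm}{\mathbf m}
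\newcommand{\sT}{\mathsf T}
\newcommand{\Bt}{\widetilde{\mathbf B}}
\newcommand{\Drig}{\mathbf D_{\mathrm{rig}}}
\newcommand{\Xtri}{X^\square_{\mathrm{tri}}(\bar r)}
\newcommand{\Utri}{U^\square_{\mathrm{tri}}(\bar r)}
\newcommand{\ud}{\underline\delta}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\slp}{sl}
\DeclareMathOperator{\mult}{mult}

\title[The trianguline variety at the boundary of weight space]{The trianguline variety and eigenvarieties at the boundary of weight space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The halo conjecture predicts that, near the boundary of weight space, the eigencurve breaks into countably many pieces which are finite over weight space. Such decompositions have been known for forms of $\GL_2$ at totally split primes. We prove one for eigenvarieties of definite unitary groups of any rank $n$, at unramified primes $p\geq4n^2(n+1)+2$, over the generic part of the boundary, and we compute the degrees of the pieces. The decomposition already exists on the trianguline variety. It comes from a result in $p$-adic Hodge theory: in this region, the slopes of a trianguline representation control the tame inertia weights of its reduction, up to an error which depends only on $n$.
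\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be an odd prime. The trianguline variety $\Xtri$, introduced by Hellmann \cite{hellmann} and studied by Breuil-Hellmann-Schraen \cite{bhs1}, \cite{bhs2}, \cite{bhs3}, is the local Galois-theoretic counterpart of an eigenvariety. Most of what is known about it concerns the neighbourhood of a generic crystalline point: there is a local model \cite{bhs3}, and Mowlavi \cite{mowlavi} has computed the tangent space at a large class of companion points. This paper is about its geometry in the large, and about that of the eigenvarieties which map to it.

For the eigencurve, the basic global prediction is the halo conjecture, which grew out of a question of Coleman-Mazur \cite{cm} and of computations of Buzzard-Kilford \cite{bk}. Over an annulus at the boundary of weight space, the eigencurve should be a countable disjoint union of pieces which are finite over the annulus, and on each piece the slope should be proportional to the valuation of the weight parameter. Liu-Wan-Xiao \cite{lwx} proved this for definite quaternion algebras over $\Q$, and Diao-Yao \cite{dy} for the eigencurve itself. Johansson-Newton \cite{jn} and Ren-Zhao \cite{rz} extended the decomposition to Hilbert modular forms when $p$ is totally split.

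The method of \cite{lwx} rests on the fact that a lower bound for the Newton polygon of $U_p$ touches an upper bound supplied by classical forms. For unitary groups of rank $n$, Ye \cite{ye} has established both bounds and observed that they do not meet when $n>2$. She also obtains a disconnectedness result over regions where one weight parameter has much smaller valuation than the others. For Hilbert modular forms at non-split primes there are computations and conjectures of Birkbeck \cite{birkbeck}. To our knowledge, no decomposition into finite pieces was known in either situation. We obtain one in both, by a local method which does not use Newton polygons.

We first describe the relevant part of weight space. Fix $n\geq2$. Let $K$ be a finite unramified extension of $\Q_p$, let $L$ be a large coefficient field and $\Sigma\coloneqq\Hom_{\Q_p}(K,L)$. The space $\cW_K$ of continuous characters of $\cO_K^\times$ is a finite union of open polydiscs over $L$. If $(\beta_k)$ is a $\Z_p$-basis of $\cO_K$, the equations
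\[
\delta(1+p\beta_k)-1=\sum_{\tau\in\Sigma}y_\tau(\delta)\tau(\beta_k)
\]
define coordinates $(y_\tau)$ on each polydisc. For $0<h<1$, we say that $\delta$ has \emph{depth} $h$ if $v(y_\tau(\delta))=h$ for all $\tau$, where $v(p)=1$; this does not depend on the basis. The \emph{halo} is the admissible open subset $\cH_K\subset\cW_K^n$ on which all the ratios $\delta_i/\delta_j$, $i\neq j$, have the same depth $h$, which may vary in $(0,1)$. For $n=2$ and $K=\Q_p$, this is the whole boundary region of \cite{lwx}.

Now let $Y$ be the eigenvariety of a definite unitary group in $n$ variables over a totally real field $F^+$, localised at an absolutely irreducible residual representation. We assume that $p$ is unramified in $F^+$ and that the group is split at all $\p\mid p$ (see \S\ref{ssecEigen}). Let $f_\p\coloneqq[F^+_\p:\Q_p]$. A point of $Y$ has a parameter $(\delta_{\p,i})_{\p\mid p,\,1\leq i\leq n}$, whose restriction to units gives the weight morphism $\omega\colon Y\to\prod_\p\cW_{F^+_\p}^n$. The numbers $v(\delta_{\p,i}(p))$ encode the slopes of the Hecke operators at $p$. Put $\Pi\coloneqq(p-1)^2/p$. Our main result is the following.

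\begin{ithm}[Theorems \ref{thmEigen} and \ref{thmDegrees}] \label{thmIntroMain}
Assume that $p\geq4n^2(n+1)+2$, and let $\cU$ be a connected component of $\prod_\p\cH_{F^+_\p}$, with depth functions $h_\p$. Then $\omega^{-1}(\cU)$ is a disjoint union of open and closed subspaces $Y_\bm$, indexed by the families of integers $\bm=(m_{\p,i,s})$ with $\p\mid p$, $1\leq i\leq n$ and $s\in\Z/f_\p$, such that:
\begin{enumerate}[label=\emph{(\arabic*)}]
\item Each $Y_\bm$ is finite over $\cU$, and the overconvergent forms supported on it make up a vector bundle on $\cU$, of some rank $d_\bm\geq0$.
\item On $Y_\bm$ we have $\displaystyle0<\frac{v(\delta_{\p,i}(p))}{\Pi h_\p}-\sum_sm_{\p,i,s}<2f_\p$.
\item There is a Laurent polynomial $P$, whose coefficients are dimensions of spaces of classical forms, such that
\[
\sum_\bm d_\bm\sT^\bm=P(\sT)\prod_\p\prod_{i<j}\prod_{\sigma\in\Z/f_\p}\Bigg(1-\prod_{e=1}^{f_\p}\Big(\frac{\sT_{\p,i,\sigma+e}}{\sT_{\p,j,\sigma+e}}\Big)^{p^e}\Bigg)^{-1}.
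\]
\end{enumerate}
\end{ithm}

Statements (1) and (2) are the analogues of the decomposition theorems of \cite{lwx} and \cite{rz}. Statement (3) says that the arithmetic progressions of slopes found in rank two are replaced by a Kostant partition function. The theorem has the following consequence, in the spirit of \cite{px} and \cite{jn}.

\begin{icor}[Corollary \ref{corClassical}]
Under the same assumption on $p$, every irreducible component of $Y$ contains classical points with any prescribed regular Hodge-Tate weights, and with arbitrarily small slopes.
\end{icor}

Let us state what we do not prove. We do not treat small or ramified primes, nor the parts of the boundary where the valuations of the $y_\tau(\delta_i/\delta_j)$ differ. We also only confine the ratio in (2) to an interval, whereas \cite{lwx} shows in rank two that it becomes constant close enough to the boundary.

The pieces $Y_\bm$ are pulled back from a decomposition of the trianguline variety (Theorem \ref{thmXtri}). The key input is the following result, which we state here for $K=\Q_p$.

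\begin{ithm}[Theorem \ref{thmLocal}] \label{thmIntroLocal}
Let $r\colon\G_{\Q_p}\to\GL_n(L)$ be trianguline of parameter $\ud$, with all $\delta_i/\delta_j$ \emph{(}$i\neq j$\emph{)} of depth $h$. Write $\delta_i(a)\equiv a^{b_i}$ for $a\in\Z_p^\times$. Write $\theta^{k_1}\oplus\dots\oplus\theta^{k_n}$ for the restriction of $\bar r^{\mathrm{ss}}$ to inertia, where $\theta$ is a fundamental character of level $N$. Then there are a permutation $\pi$ and numbers $j_i\in b_i-\frac{p-1}{p^N-1}k_{\pi(i)}+(p-1)\Z$ such that
\[
\sum_{i=1}^n\left|\frac{v(\delta_i(p))}{h}-\Big(1-\frac1p\Big)j_i\right|\leq2n(n+1).
\]
\end{ithm}

The error does not depend on $p$, on $h$ or on the size of the slopes. For fixed $\bar r$ and large $p$, the ratios $v(\delta_i(p))/h$ therefore avoid a periodic sequence of gaps, and these gaps disconnect $\Xtri$. For general $K$, we write $v(\delta_i(p))$ as a sum of $[K:\Q_p]$ \emph{partial slopes}, and we prove the estimate for each of them. The idea that the halo should be related to reductions modulo $p$ goes back, for $n=2$, to Buzzard-Gee \cite{bg}; see Arsovski \cite{arsovski} for results in that direction. In rank two, Theorem \ref{thmIntroLocal} is consistent with the halo slopes given by the ghost theorem \cite{ltxz}.

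The proof goes as follows. We show that $\Drig(r)$ converges on the annulus $0<v(X)<h$. On the smaller annulus $h/p<v(X)<h$, which is essentially a fundamental domain for $\varphi$, the triangulation has a unique $\Gamma$-equivariant splitting. This splitting is orthogonal, up to an error $O(h)$, for the norms coming from a Galois-stable lattice; the estimate is analogous to Simpson's main estimate for harmonic bundles \cite{simpson}. Using the operator $\psi$, we then lift a basis of the $(\varphi,\Gamma)$-module of $\bar r$ to a nearly orthonormal basis on this annulus. Its coordinates in the splitting are Laurent series whose growth is governed by the slopes, and whose exponents are prescribed modulo $p-1$ by $\bar r$. A convexity argument compares the two. The technique of inverting $\gamma-1$ on the kernel of $\psi$ is that of Cherbonnier-Colmez \cite{cc} and Colmez \cite{colmez}; our task is to carry it out with the optimal radius and with uniform bounds.

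\subsubsection*{Notation}
We write $K$ for the unramified extension of $\Q_p$ of degree $f$, $\G_K$ for its absolute Galois group, and $q\coloneqq p^f$. The coefficient field $L$ has ring of integers $\cO$, uniformiser $\varpi$ and residue field $k_L$; we enlarge it when convenient. The cyclotomic character $\chi$ identifies $\Gamma\coloneqq\mathrm{Gal}(K(\mu_{p^\infty})/K)$ with $\Z_p^\times$. We write $\Gamma=\Delta\times\gamma^{\Z_p}$, with $\Delta$ finite and $\chi(\gamma)=1+p$. A vector on which $\Delta$ acts by $\chi^b$ is said to have \emph{type} $b\in\Z/(p-1)$.

We write $\cR$ for the Robba ring over $L$ in the variable $X$, with $\varphi(X)=(1+X)^p-1$ and $g(X)=(1+X)^{\chi(g)}-1$ for $g\in\Gamma$, and $t\coloneqq\log(1+X)$. The Robba ring of $K$ over $L$ is $\cR_{L,K}=\prod_{s\in\Z/f}\cR$, where $\Gamma$ preserves the factors and $\varphi$ maps the factor $s-1$ to the factor $s$. A module $D$ over it is written $(D_s)_s$. For a character $\delta$ of $K^\times$, the rank one $(\varphi,\Gamma)$-module $\cR_{L,K}(\delta)$ is that of \cite[Construction 6.2.4]{kpx}. We denote by $\delta^\circ$ the character with $\delta^\circ(p)=1$ which agrees with $\delta$ on $\cO_K^\times$, and we view it as a character of $\G_K$, so that $\Drig(\delta^\circ)=\cR_{L,K}(\delta^\circ)$. For a representation $T$ over $\cO$, we write $\bD(T)$ for its étale $(\varphi,\Gamma)$-module and $\bD^\dagger(T)$ for the overconvergent submodule \cite{cc}. Finally, $[s=\sigma]$ is $1$ if $s=\sigma$ and $0$ otherwise.

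\section{\texorpdfstring{$(\varphi,\Gamma)$}{(phi,Gamma)}-modules near the boundary of weight space}

In this section, we construct models of triangular $(\varphi,\Gamma)$-modules on an explicit annulus, and we study $\gamma-1$ on them. We fix $\eta\in L$ of valuation $h\in(0,1)$ and put $I\coloneqq(h/p,h)$.

\subsection{Annuli}

For an interval $J\subset(0,\infty)$, let $\cR^J$ be the ring of Laurent series $g=\sum c_kX^k$ converging for $v(X)\in J$. For $x\in J$, put $v_x(g)\coloneqq\min_k(v(c_k)+kx)$. We write $\cR^{[x]}$ when $J=\{x\}$; this is a field if $x$ is irrational. The function $x\mapsto v_x(g)$ is concave and piecewise affine. If $g$ has type $b$, its slopes are integers congruent to $b$ modulo $p-1$, as one sees from the dominant monomial at an irrational $x$. We say that an operator \emph{gains} $c$ for a valuation if it increases the valuation of every element by at least $c$.

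For $J\subset(0,1)$, the ring $\cR^{J/p^k}$ is the orthogonal direct sum of the $X^a\varphi^k(\cR^J)$, $0\leq a<p^k$. Hence each $g\in\cR^{J/p^k}$ is uniquely of the form $\sum_{0\leq a<p^k}(1+X)^a\varphi^k(g_a)$ with $g_a\in\cR^J$, and
\begin{equation} \label{eqDecomp}
\min_av_x(g_a)\leq v_{x/p^k}(g)\leq\min_av_x(g_a)+x\qquad(x\in J).
\end{equation}
By definition, $\psi^k(g)=g_0$. Since $\gamma(X)/X\equiv1+X^{p-1}+X^p\pmod p$, we also have, for all $k\in\Z$,
\begin{equation} \label{eqGammaMonomial}
(\gamma-1)X^k\in X^k\,(p,X^{p-1})\,\Z_p\ps X,\qquad(\gamma-1)X^{pk}\in X^{pk}\,(p,X^{p})\,\Z_p\ps X.
\end{equation}

\subsection{Modules of rank one} \label{ssecRankOne}

Consider the $\eta$-adically convergent sums
\[
S\coloneqq\sum_{k\geq0}(\eta/X)^k\cO\ps X\quad\subset\quad S'\coloneqq\sum_{k\geq0}(\eta/X^p)^k\cO\ps X.
\]
These are $\Gamma$-stable local rings, with maximal ideals $\m_S=(\varpi,X,\eta/X)$ and $\m_{S'}=(\varpi,X,\eta/X^p)$. We have $S\subset\cR^{(0,h)}$, $S'\subset\cR^{(0,h/p)}$ and $\varphi(S)\subset S'$.

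\begin{dfn}
Let $M$ be a $(\varphi,\Gamma)$-module of rank one over $\cR_{L,K}$. A basis $(e_s)_s$ of $M$ is \emph{good} if the $e_s$ are eigenvectors for $\Delta$, and if $\varphi(e_{s-1})=P_se_s$ and $\gamma(e_s)=G_se_s$ with
\[
P_s\in L^\times X^\Z(1+\m_{S'}),\qquad G_s\in1+y_s+\eta\m_S+X^p\cO\ps X,\qquad y_s\in\eta\cO.
\]
It is \emph{generic} if moreover $v(y_s)=h$ for all $s$.
\end{dfn}

Tensor products and duals of good bases are good, and $y_s\bmod\varpi\eta$ is additive.

We need two explicit families of modules (compare \cite[\S3]{cd}). Let $X_0\in X+X^2\Z_p\ps X$ be the component of type $1$ of $X$. Put $Q\coloneqq\varphi(X_0)/X_0$ and $U\coloneqq\varphi(X_0)/X_0^p\in1+pX^{1-p}\Z_p\ps X$. For $0\leq e<f$, viewed as an element of $\Z/f$, put
\[
\alpha_e\coloneqq p^e\frac{p-1}{q-1},\qquad\lambda_e\coloneqq\prod_{m\geq0,\ m\equiv e\ (f)}\varphi^m(Q/p).
\]
For $\sigma\in\Z/f$, we define étale modules $N_\sigma$ and $N'_\sigma$ with $\Delta$-invariant bases by
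\begin{align*}
N_\sigma\colon\quad&P_s=Q^{[s=\sigma]},&&G_s=\lambda_{s-\sigma}/\gamma(\lambda_{s-\sigma})\in1+X\Z_p\ps X,\\
N'_\sigma\colon\quad&P_s=X_0^{(p-1)[s=\sigma]}U^{\alpha_{s-1-\sigma}},&&G_s=(\gamma(X_0)/X_0)^{\alpha_{s-\sigma}}.
\end{align*}
In $N'_\sigma$, the vector $e_s$ transforms under $\varphi$ and $\gamma$ like the formal power $X_0^{\alpha_{s-\sigma}}$. In particular the $(q-1)$-th tensor power of $N'_\sigma$ is trivial. The module $N_\sigma$ is the Wach module \cite{berger04} of a crystalline character with a single nonzero Hodge-Tate weight, and the $\lambda_{s-\sigma}e_s$ are its crystalline periods. The restriction of this character to $\cO_K^\times$ is $\tau_\sigma^{-1}$, where $\sigma\mapsto\tau_\sigma$ is a bijection $\Z/f\to\Sigma$.

The $P_s$ of the two modules are congruent modulo $p$. So are the $G_s$, since their ratios modulo $p$ form a $\varphi$-invariant element of $(1+X\mathbb F_p\ps X)^f$. Hence $N'_\sigma$ corresponds to the Teichmüller lift of the reduction of the character of $N_\sigma$.

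\begin{prop} \label{propGoodBasis}
Let $\delta\colon K^\times\to L^\times$ satisfy $v(y_\tau(\delta))\geq h$ for all $\tau\in\Sigma$. Then $\bD^\dagger(\cO(\delta^\circ))$ has a good basis with $y_s\equiv y_{\tau_s}(\delta)\pmod{\varpi\eta}$. It is also a good basis of $\cR_{L,K}(\delta)$, once one of the $P_s$ is multiplied by $\delta(p)$.
\end{prop}

\begin{proof}
Unramified twists only multiply one of the $P_s$ by a constant. We have $\alpha_e\equiv[e=0]\pmod p$, so replacing $e_\sigma$ by $X_0^{-1}e_\sigma$ gives a good basis of $N'_\sigma$ with $y_s=0$. Twisting by a power of $N'_\sigma$, we may thus assume that $\delta=\delta^\circ$ and $\delta\equiv1\pmod\eta$.

Put $A\coloneqq\cO/\eta$, which is an $\mathbb F_p$-algebra, and $\bE^+\coloneqq A\ps X^f\subset\bE\coloneqq A(\!(X)\!)^f$. By \cite{herr}, the group $H^1(\G_K,A)=\Hom(K^\times,A)$ is the quotient of the kernel of
\[
d\colon\bE^\Delta\oplus\bE^\Delta\to\bE^\Delta,\qquad d(a,b)\coloneqq(\gamma-1)a-(\varphi-1)b,
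\]
by the coboundaries $((\varphi-1)u,(\gamma-1)u)$. We use two facts about $d$.

(i) \emph{A class $c$ with $c(1+p\beta)=\sum_sc_s\tau_s(\beta)$ is represented by a cocycle $(a,b)$ in $X^{-p}\bE^+\oplus\bE^+$ with $b_s(0)=c_s$.} Indeed, modulo $p^2$, the module $N'_\sigma\otimes N_\sigma^{-1}$ has $P=1+pa$ and $G=1+pb$, with $a\in X^{1-p}\mathbb F_p\ps X^f$, $b\in\mathbb F_p\ps X^f$ and $b_s(0)=[s=\sigma]$. Its character sends $1+p\beta$ to $1+p\tau_\sigma(\beta)$. These $f$ classes, together with the unramified class (for which $a$ is constant and $b=0$), form a basis of $H^1(\G_K,A)$.

(ii) \emph{For $k\geq0$, every $\Delta$-invariant $c\in X^{-pk}\bE^+$ is of the form $d(a,b)$ with $a\in X^{-p(k+1)}\bE^+$ and $b\in X^{-k}\bE^+$.} We first solve $(\psi-1)b=\psi(c)$ in $X^{-k}\bE^+$. This is possible for three reasons: $\psi$ is nilpotent on $X^{-k}\bE^+/X^{-1}\bE^+$ for $k\geq1$; the $\Delta$-invariants of $X^{-1}\bE^+$ lie in $\bE^+$; and $\psi-1$ is surjective on $\bE^+$, because $(\psi-1)\sum_{j\geq1}\varphi^j(g)=g$ for $g\in X\bE^+$ and $\psi$ kills $1+X$. Now $c+(\varphi-1)b$ is killed by $\psi$, so it lies in $\bigoplus_{0<j<p}(1+X)^j\varphi(X^{-k}\bE^+)$. On $(1+X)^j\varphi(g)$, the operator $\gamma-1$ acts by $g\mapsto((1+X)^j\gamma-1)g$, and by \eqref{eqGammaMonomial} this maps $X^{-k-1}\bE^+$ onto $X^{-k}\bE^+$. This gives $a$, and we average over $\Delta$.

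We now construct a $\Delta$-invariant basis of $\bD(\cO(\delta))$ by successive approximation. Suppose that, for some $k\geq1$, we have such a basis with
\[
P=1+a+\eta^{k+1}a',\qquad G=1+b+\eta^{k+1}b',\qquad a\in(\eta/X^p)S'^f,\quad b\in\eta S^f,
\]
where $a,b,a',b'$ are $\Delta$-invariant. For $k=1$ this is provided by (i), applied to the class $(\delta-1)/\eta$; in that case $b_s\equiv y_{\tau_s}(\delta)\pmod{\eta\m_S}$. The element
\[
c\coloneqq(\gamma-1)a-(\varphi-1)b+\gamma(a)b-\varphi(b)a
\]
lies in $\eta S'^f$, because \eqref{eqGammaMonomial} gives $(\gamma-1)a\in(p,X^p)(\eta/X^p)S'^f$. The relation $\gamma(P)G=\varphi(G)P$ gives $c\equiv-\eta^{k+1}d(a',b')\pmod{\eta^{k+2}}$. The coefficient of $X^{-m}$ in an element of $\eta S'$ is divisible by $\eta^{k+2}$ for $m>pk$. Hence $d(a',b')\bmod\eta$ lies in $X^{-pk}\bE^+$.

By (ii) and (i), the pair $(a',b')\bmod\eta$ is therefore the sum of a coboundary and of an element of $X^{-p(k+1)}\bE^+\oplus X^{-k}\bE^+$. Multiplying the basis by a suitable $1+\eta^{k+1}u$ removes the coboundary. We absorb the rest into $a$ and $b$, which changes $b$ by an element of $\eta\m_S^f$. This is the step from $k$ to $k+1$. The process converges to a good basis. Its matrices are overconvergent, so it is a basis of $\bD^\dagger(\cO(\delta))$.
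\end{proof}

\subsection{The operator \texorpdfstring{$\gamma-1$}{gamma-1}}

Let $M$ have a good basis $(e_s)$. For $J\subset(0,h)$, put $M^J\coloneqq\bigoplus_s\cR^Je_s$, with $v_x(\sum g_se_s)\coloneqq\min_sv_x(g_s)$. The group $\Gamma$ acts isometrically on $M^J$, and $M^{J/p^k}=\bigoplus_{0\leq a<p^k}(1+X)^a\varphi^k(M^J)$.

\begin{lem} \label{lemGamma}
\begin{enumerate}[label=\emph{(\arabic*)}]
\item For $J\subset(0,h)$, the operator $\gamma-1$ is bijective on $(M^{J/p})^{\psi=0}$.
\item If the basis is generic, then $\gamma-1$ is bijective on $M^I$.
\item If the basis is generic, $x\in I$, $k\geq0$ and $m\in M_s^{[x/p^k]}$, then
\[
v_{x/p^k}((\gamma-1)m)\leq v_{x/p^k}(m)+2h.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $0<x<h$. By \eqref{eqGammaMonomial}, the operator $\gamma-1$ gains $\min((p-1)x,h)>x$ for $v_x$, and hence so does $\gamma^{p^j}-1$ for $j\geq0$. For $u\in\Z_p^\times$, the element $(1+X)^u-1$ is a unit of $\cR^{(0,h)}$ of valuation $x$. Therefore:
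\begin{equation} \label{eqTwisted}
(1+X)^u\gamma^{p^j}-1\ \text{ is bijective on $M^J$ and increases $v_x$ by exactly $x$.}
\end{equation}
Since $\gamma((1+X)^a\varphi(m))=(1+X)^a\varphi((1+X)^a\gamma(m))$, this proves (1).

For (2), fix $s$ and $x\in I$. As $p\geq3$, we can choose a real number $c$ with
\[
\frac{px-h}{p-1}<c<\min(px-h,\,x).
\]
For $k=pm+a$ with $0\leq a<p$, put $\ell(k)\coloneqq pmx+ac$. Define a modified valuation by $v'(\sum c_kX^ke_s)\coloneqq\min_k(v(c_k)+\ell(k))$. Since $(p-1)(x-c)<h-x$, we have
\begin{equation} \label{eqEquivalent}
v'\leq v_x\leq v'+h-x.
\end{equation}
The increments $\ell(k+1)-\ell(k)$ are $c$ and $px-(p-1)c$, which both lie in $(0,h)$. So multiplication by $X$ and by $\eta/X$ has a positive gain for $v'$, and so does multiplication by any element of $\m_S$. Multiplication by $X^p$ gains $px>h$. For $p\nmid k$ we have $\ell(k+p-1)-\ell(k)=px-c$, so by \eqref{eqGammaMonomial} the operator $ge_s\mapsto((\gamma-1)g)e_s$ gains $\min(1,px-c)>h$.

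It follows that $\gamma-1-y_s$ gains some constant greater than $h=v(y_s)$. Hence $\gamma-1$ increases $v'$ by exactly $h$, and it is inverted by a geometric series. This series does not depend on $x$ and converges for every $x\in I$, which proves (2). By \eqref{eqEquivalent}, we also get
\begin{equation} \label{eqTop}
v_x((\gamma-1)m)\leq v_x(m)+2h-x.
\end{equation}

For (3), write $m=\sum_a(1+X)^a\varphi^k(m_a)$ and put $\mu(m)\coloneqq\min_av_x(m_a)$. Up to an additive constant, \eqref{eqDecomp} says that $\mu\leq v_{x/p^k}\leq\mu+x$. The operator $\gamma$ is an isometry for $\mu$, and it permutes the summands according to multiplication by $1+p$ on $\Z/p^k$. Suppose that $a\neq0$ has an orbit of length $p^j$. Then $a((1+p)^{p^j}-1)=p^ku$ with $u\in\Z_p^\times$, so $\gamma^{p^j}-1$ acts on the summand $a$ as in \eqref{eqTwisted}. For $m$ supported on this orbit, we obtain
\[
\mu((\gamma-1)m)\leq\mu((\gamma^{p^j}-1)m)=\mu(m)+x.
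\]
On the summand $a=0$ we use \eqref{eqTop}. As $x<2h-x$, we get $\mu((\gamma-1)m)\leq\mu(m)+2h-x$ for all $m$, and (3) follows.
\end{proof}

\subsection{Triangular modules}

\begin{prop} \label{propModel}
Let $D$ be a $(\varphi,\Gamma)$-module over $\cR_{L,K}$ with a triangulation $\Fil_\bullet$ whose graded pieces $M_1,\dots,M_n$ have good bases. These bases lift to a basis of $D$, adapted to $\Fil_\bullet$ and made of eigenvectors for $\Delta$, in which the matrix of $\gamma$ has entries in $\cR^{(0,h)}$ and the matrix of $\varphi$ has entries in $\cR^{(0,h/p)}$.
\end{prop}

These matrices are triangular with invertible diagonal entries. For $J\subset(0,h)$, the basis therefore defines a $\Gamma$-module $D^J$ over $\cR^J$, with operators $\varphi\colon D^J\to D^{J/p}$ and $\psi\colon D^{J/p}\to D^J$.

\begin{proof}
We use induction on $n$. After twisting by $M_n^{-1}$, the module $D$ is an extension of $\cR_{L,K}$ by a module $D'$ which has such a basis. Choose a $\Delta$-invariant lift $\xi\in D$ of $1$, and put $a\coloneqq(\varphi-1)\xi$ and $b\coloneqq(\gamma-1)\xi$. For $k$ large and $x\coloneqq h/p^k$, we have
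\[
a\in D'^{(0,x/p)},\qquad b\in D'^{(0,x)}.
\]
It is enough to show that, if $k\geq1$, another lift satisfies the same conditions with $px$ in place of $x$.

Replace $\xi$ by $\xi-\psi(a)$. Since $(\gamma-1)a=(\varphi-1)b$, this replaces $b$ by $\psi(b)\in D'^{(0,px)}$. It replaces $a$ by $a^0+\psi(a)$, where $a^0\coloneqq(1-\varphi\psi)a$ and $\psi(a)\in D'^{(0,x)}$. We have $\psi(a^0)=0$ and
\[
(\gamma-1)a^0=-(1-\varphi\psi)b\in(D'^{(0,x)})^{\psi=0}.
\]
By Lemma \ref{lemGamma}(1) and dévissage, $\gamma-1$ is bijective on both $(D'^{(0,x)})^{\psi=0}$ and $(D'^{(0,x/p)})^{\psi=0}$. Hence $a^0\in D'^{(0,x)}$.
\end{proof}

\section{Slopes and reduction modulo \texorpdfstring{$p$}{p}}

In this section, we define partial slopes and we prove the general form of Theorem \ref{thmIntroLocal}.

\subsection{Valuations, exponents and partial slopes} \label{ssecSlopes}

Normalise the valuation $\val$ of $\mathbb C_p^\flat$ by $\val(X)=1$. For a closed interval $J$, let $\Bt^J$ be the usual period ring \cite[\S2]{berger02}, whose valuations are given by $v_x(\sum p^k[a_k])=\inf_k(k+x\val(a_k))$ for $x\in J$. Let $r$ be a representation of $\G_K$ over $L$ with a stable lattice $T$, and let $D\coloneqq\Drig(r)$. The lattice gives a tensor product valuation $V_x$ on $r\otimes_{\Q_p}\Bt^J$. For $J$ close to $0$, it restricts to the sections $D^J$ of $D$ on the corresponding annulus. For small $x$, it has the following properties.
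\begin{enumerate}[label=(V\arabic*)]
\item $V_x$ is $\Gamma$-invariant, $V_x(gd)=v_x(g)+V_x(d)$ for $g\in\cR^J$ and $d\in D^J_s$, and $V_{x/p}(\varphi(d))=V_x(d)$.
\item If $\mathbf f$ is a basis of $\bD^\dagger(T)$ and $v_x^{\mathbf f}$ is the minimum of $v_x$ over the coordinates in $\mathbf f$, then $|V_x-v_x^{\mathbf f}|\leq Cx$ for a constant $C$.
\item If $d\in\bD^\dagger(T)$ has a nonzero reduction $\bar d\in(T/\varpi)\otimes\mathbb C_p^\flat$, then $V_x(d)=x\val(\bar d)$ for $x$ small enough, depending on $d$.
\end{enumerate}
Indeed, $\mathbf f$ and a basis of $T$ differ by an invertible matrix of overconvergent Witt vectors \cite{cc}, \cite{bc}, and such a Witt vector satisfies $v_x\geq-Cx$ for small $x$. When $D$ has a basis as in Proposition \ref{propModel}, we extend $V_x$ to all $x\in(0,h)$ by $V_x(d)\coloneqq V_{x/p^k}(\varphi^k(d))$ for $k$ large.

\begin{dfn}
Let $\bar\theta\colon\G_K\to k_L^\times$ be a character, and let $\bar e\in\bD(\bar\theta)_s$ be nonzero of type $b$. The \emph{exponent} of $\bar\theta$ at $s$ is
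\[
a_s(\bar\theta)\coloneqq b-\val(\bar e)\in\Q/(p-1)\Z;
\]
it does not depend on $\bar e$. For $\bar r\colon\G_K\to\GL_n(k_L)$, choose an unramified extension $K'/K$ over which $\bar r^{\mathrm{ss}}$ is a sum of characters $\bar\theta_1,\dots,\bar\theta_n$, and an index $s'$ of $K'$ above $s$. We put $a_{s,l}(\bar r)\coloneqq a_{s'}(\bar\theta_l)$.
\end{dfn}

The basis vector $e_s$ of $N'_\sigma$ has $\val(\bar e_s)=\alpha_{s-\sigma}$. Hence the reduction of $\tau_s^k$ has exponent $k(p-1)/(q-1)$ at $s$, and the $a_{s,l}(\bar r)$ are rescaled tame inertia weights, as in Theorem \ref{thmIntroLocal}.

The $(\varphi,\Gamma)$-module of $\bar r^{\mathrm{ss}}$ over $K'$ is obtained from that over $K$ by extension of scalars. This identifies their components $s'$ and $s$, compatibly with $\Gamma$ and $\val$. Multiplying by powers of $X_0$, we deduce that $\bD(\bar r^{\mathrm{ss}})_s$ has a basis $(\bar d_l)$, with $\bar d_l$ of type $b_l$ and of valuation $\nu_l$, such that
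\begin{equation} \label{eqResidualBasis}
0\leq\nu_l<1,\qquad b_l-\nu_l\equiv a_{s,l}(\bar r),\qquad\val(\bar d_1\wedge\dots\wedge\bar d_n)=\sum_l\nu_l.
\end{equation}

Now let $\ud$ be a character of $(K^\times)^n$ whose ratios $\delta_i/\delta_j$, $i\neq j$, all have depth $h$. Assume that $D[1/t]$ has a filtration $\Fil_\bullet$ with graded pieces $\cR_{L,K}(\delta_i)[1/t]$. This filtration is unique, because characters of depth $h<1$ are not algebraic. Put
\[
r_i\coloneqq\textstyle\bigwedge^ir\otimes(\delta_1^\circ\cdots\delta_i^\circ)^{-1},
\]
with the lattice induced by $T$. The line $\bigwedge^i\Fil_i$ provides $\Gamma$-invariant elements $\iota_{i,s}\in\Drig(r_i)_s[1/t]$, each unique up to $L^\times$. They satisfy $\varphi(\iota_{i,s-1})=c_s\iota_{i,s}$, with constants $c_s$ whose product is $\delta_1(p)\cdots\delta_i(p)$. By (V1), the functions $x\mapsto V_x(\iota_{i,s})$ extend uniquely to continuous functions on $(0,\infty)$ such that $V_x(\iota_{i,s-1})=v(c_s)+V_{x/p}(\iota_{i,s})$.

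\begin{dfn}
The \emph{partial slopes} of $(T,\ud)$ are the numbers $\slp_{i,s}$, for $1\leq i\leq n$ and $s\in\Z/f$, defined by
\[
\slp_{1,s}+\dots+\slp_{i,s}=V_h(\iota_{i,s})-V_{h/p}(\iota_{i,s}).
\]
\end{dfn}

Summing over $s$ gives
\begin{equation} \label{eqSumSlopes}
\sum_{s\in\Z/f}\slp_{i,s}=v(\delta_i(p)).
\end{equation}

\subsection{The main estimate}

\begin{thm} \label{thmLocal}
Let $r\colon\G_K\to\GL_n(L)$ be trianguline of parameter $\ud$, with all $\delta_i/\delta_j$ \emph{(}$i\neq j$\emph{)} of depth $h$. Let $T$ be a stable lattice, with reduction $\bar r$. For each $s\in\Z/f$, there are a permutation $\pi$ and rational numbers $j_i\equiv a_s(\bar\delta_i^\circ)-a_{s,\pi(i)}(\bar r)\pmod{p-1}$ such that
\[
\sum_{i=1}^n\left|\frac{\slp_{i,s}}{h}-\Big(1-\frac1p\Big)j_i\right|\leq2n(n+1).
\]
\end{thm}

The rest of the section is devoted to the proof. The possible $j_i$ form a discrete set, so it is enough to prove the inequality up to an arbitrarily small error.

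Choose a basis of $T$ adapted to a composition series of $\bar r$, and rescale its blocks by powers of an element of very small positive valuation in an extension of $L$. This gives a stable lattice with semisimple reduction, and changes the partial slopes by arbitrarily little. So we may assume that $\bar r$ is semisimple. Twisting by $(\delta_1^\circ)^{-1}$ does not change the statement, so we may also assume that $v(y_\tau(\delta_i))\geq h$ for all $i$ and $\tau$.

Proposition \ref{propGoodBasis} now gives good bases of the $M_i\coloneqq\cR_{L,K}(\delta_i)$, and the induced bases of $M_i\otimes M_j^{-1}$ are generic for $i\neq j$. We lift them to $D=\Drig(r)$ by Proposition \ref{propModel}. From now on $s$ is fixed. We write $\epsilon_i\in M_{i,s}$ for the good basis vector and $e_i\in D_s$ for its lift.

View $\epsilon_i$ in $\bD^\dagger(\cO(\delta_i^\circ))$, and let $b'_i$ be its type and $\nu'_i$ the valuation of its reduction. Then $b'_i-\nu'_i\equiv a_s(\bar\delta_i^\circ)$. We have $V_x(\epsilon_i^{\pm1})=\pm\nu'_ix$ for small $x$ by (V3). This persists on $(0,h)$ by (V1), because the valuations of the $P_s$ are linear on $(0,h/p)$. We may take $\iota_{i,s}=e_1\wedge\dots\wedge e_i\otimes(\epsilon_1\cdots\epsilon_i)^{-1}$. Hence the function
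\[
Q_i(x)\coloneqq V_x(e_1\wedge\dots\wedge e_i)-V_x(e_1\wedge\dots\wedge e_{i-1})
\]
extends continuously to $(0,h]$, and
\begin{equation} \label{eqQ}
Q_i(h)-Q_i(h/p)=\slp_{i,s}+(1-1/p)h\nu'_i.
\end{equation}
The character $r_n$ is unramified, so $V_x(\iota_{n,s})$ is constant. Therefore $\sum_iQ_i$ is affine on $(0,h]$.

Let $F_i\subset D^\vee$ be the annihilator of $\Fil_{i-1}$. Then $F_i\otimes M_i$ is an extension of $\cR_{L,K}$ by $E_i\coloneqq F_{i+1}\otimes M_i$, and $E_i$ has $n-i$ graded pieces, all with generic bases. By Lemma \ref{lemGamma}(2), there is a unique $\gamma$-invariant lift $\xi_i\in(F_i\otimes M_i)_s^I$ of $1$. By uniqueness it is also $\Delta$-invariant. Write $\xi_i=u_i\otimes\epsilon_i$. Then $u_i$ is a linear form on $D_s^I$ of type $-b'_i$, and the matrix $(u_i(e_j))$ is unitriangular.

\begin{lem} \label{lemOrthogonal}
For $x\in I$, we have $V_x(u_i)\geq-Q_i(x)-2(n-i)h$.
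\end{lem}

\begin{proof}
By continuity we may take $x$ irrational. Let $k$ be large and $x'\coloneqq x/p^k$. We work in the component $s+k$, over the field $\cR^{[x']}$. Give $D^{[x']}$ the valuation $v_{x'}^{\mathbf f}$ of (V2), and give its subquotients and tensor constructions the induced valuations, all denoted by $V'$. By (V1) and (V2), the operator $\gamma$ changes $V'$ by $O(x')$. Moreover $V'(\varphi^k(u_i))=V_x(u_i)+O(x')$, and the image of $\varphi^k(e_i)$ in $\Fil_i/\Fil_{i-1}$ has valuation $Q_i(x)+O(x')$. So it is enough to show that
\begin{equation} \label{eqXi}
V'(\varphi^k(\xi_i))\geq-2(n-i)h-O(x').
\end{equation}

We first show that, for $z\in E_i^{[x']}$,
\begin{equation} \label{eqDevissage}
V'(z)\geq V'((\gamma-1)z)-2(n-i)h-O(x').
\end{equation}
On each graded piece, $V'$ differs from $v_{x'}$ by a constant, so Lemma \ref{lemGamma}(3) gives such an inequality with loss $2h$. Suppose that it holds with losses $c'$ and $c''$ on a stable subspace and on the quotient. Write $z=z'+z''$, with $z'$ in the subspace and $V'(z'')\geq V'((\gamma-1)z)-c''$. Then $V'((\gamma-1)z')\geq V'((\gamma-1)z)-c''-O(x')$. So the inequality holds on the whole space with loss $c'+c''+O(x')$. This proves \eqref{eqDevissage}.

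Now $1$ has valuation $0$ in the quotient $(F_i\otimes M_i)/E_i$. Choose a lift $\xi$ of $1$ with $V'(\xi)=0$, and put $z\coloneqq\xi-\varphi^k(\xi_i)\in E_i^{[x']}$. Then $(\gamma-1)z=(\gamma-1)\xi$ has valuation at least $-O(x')$. Hence \eqref{eqDevissage} gives \eqref{eqXi}.
\end{proof}

\begin{lem} \label{lemLift}
For every $\varepsilon>0$, the basis \eqref{eqResidualBasis} lifts to elements $d_l\in\bD^\dagger(T)_s\cap D_s^{(0,h)}$ of type $b_l$ such that, for all $i,l$ and all $x\in I$,
\[
v_x(u_i(d_l))\geq V_x(u_i)-x-\varepsilon.
\]
\end{lem}

\begin{proof}
For every $k$ we have $\val(\varphi^k(\bar d_l))\geq0$. So the coordinates of $\varphi^k(\bar d_l)$ in the reduction of $\mathbf f$ lie in $X^{-N}k_L\ps X$, with $N$ independent of $k$. Lift them to $X^{-N}\cO\ps X$ and take the component of type $b_l$. We obtain a lift $\tilde d_l\in\bD^\dagger(T)_{s+k}$ of $\varphi^k(\bar d_l)$. It lies in $D^{(0,x_1)}$ and satisfies $V_x(\tilde d_l)\geq-C'x$ for $x<x_1$, with $x_1$ and $C'$ independent of $k$.

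Put $d_l\coloneqq\psi^k(\tilde d_l)$. It lifts $\bar d_l$, and it lies in $D^{(0,h)}$ as soon as $p^kx_1\geq h$. We have $u_i(d_l)=\psi^k\langle\varphi^k(u_i),\tilde d_l\rangle$. By \eqref{eqDecomp},
\[
v_x(u_i(d_l))\geq V_{x/p^k}(\varphi^k(u_i))+V_{x/p^k}(\tilde d_l)-x\geq V_x(u_i)-x-C'p^{-k}.
\]
It remains to take $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLocal}]
Put $g_{il}\coloneqq u_i(d_l)\in\cR^I$; it has type $b_l-b'_i$. The two lemmas give, for $x\in I$,
\begin{equation} \label{eqLower}
v_x(g_{il})+Q_i(x)-\nu_lx\geq-2(n-i+1)h-\varepsilon.
\end{equation}
Write $d_1\wedge\dots\wedge d_n=g\,e_1\wedge\dots\wedge e_n$ with $g\in\cR^{(0,h)}$, so that $g=\det(g_{il})$ on $I$. The function $v_x(g)+\sum_iQ_i(x)=V_x(d_1\wedge\dots\wedge d_n)$ is concave on $(0,h)$. By (V3) and \eqref{eqResidualBasis}, it equals $x\sum_l\nu_l$ for small $x$. Hence it is at most $x\sum_l\nu_l$ on all of $(0,h)$.

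Let $x_*$ be the midpoint of $I$. Expanding the determinant, we find a permutation $\pi$ such that
\begin{equation} \label{eqUpper}
\sum_i\big(v_{x_*}(g_{i\pi(i)})+Q_i(x_*)-\nu_{\pi(i)}x_*\big)\leq0.
\end{equation}
Let $m_i$ be the right derivative of $v_x(g_{i\pi(i)})$ at $x_*$; it is congruent to $b_{\pi(i)}-b'_i$ modulo $p-1$. Put
\[
Z_i(x)\coloneqq v_{x_*}(g_{i\pi(i)})+m_i(x-x_*)+Q_i(x)-\nu_{\pi(i)}x+2(n-i+1)h+\varepsilon.
\]
A concave function lies below its tangent lines, so \eqref{eqLower} shows that $Z_i\geq0$ on $[h/p,h]$. The sum $\sum_iZ_i$ is affine, and by \eqref{eqUpper} its value at $x_*$ is at most $n(n+1)h+n\varepsilon$. Therefore
\[
\sum_i|Z_i(h)-Z_i(h/p)|\leq\sum_i\big(Z_i(h)+Z_i(h/p)\big)\leq2n(n+1)h+2n\varepsilon.
\]
By \eqref{eqQ}, we have $Z_i(h)-Z_i(h/p)=\slp_{i,s}-(1-1/p)hj_i$, where $j_i\coloneqq\nu_{\pi(i)}-m_i-\nu'_i$. Finally,
\[
j_i\equiv(b'_i-\nu'_i)-(b_{\pi(i)}-\nu_{\pi(i)})\equiv a_s(\bar\delta_i^\circ)-a_{s,\pi(i)}(\bar r)\pmod{p-1}.\qedhere
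\]
\end{proof}

\section{The halo}

In this section, we decompose the trianguline variety over the halo and we deduce Theorem \ref{thmIntroMain}. We assume throughout that $p\geq4n^2(n+1)+2$, and we recall that $\Pi=(p-1)^2/p$.

\subsection{The trianguline variety}

The halo $\cH_K$ meets each connected component of $\cW_K^n$ in a nonempty geometrically connected set. To see this, use as coordinates $\delta_1$, one of the $y_\tau(\delta_2/\delta_1)$, say $y$, and the quotients by $y$ of the other $y_\tau(\delta_i/\delta_1)$. The intersection is then the product of a polydisc, of the annulus $0<v(y)<1$, and of an affinoid whose reduction is the complement of finitely many hyperplanes.

Fix $\bar r\colon\G_K\to\GL_n(k_L)$. Let $\Utri$ be the set of pairs $(r,\ud)$, where $r$ is a framed deformation of $\bar r$ which is trianguline of regular parameter $\ud$. The trianguline variety $\Xtri$ is its reduced Zariski closure, and $\Utri$ is Zariski-open and dense in it \cite[Théorème 2.6]{bhs1}. Let $\omega\colon\Xtri\to\cW_K^n$ be the weight morphism. The framing gives a lattice at each point. By Kedlaya's slope theory and density, we have
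\begin{equation} \label{eqPositive}
v(\delta_1(p)\cdots\delta_i(p))\geq0\quad\text{on }\Xtri.
\end{equation}

Let $\cU$ be a connected component of $\cH_K$. The exponents $a_s(\bar\delta_i^\circ)$ are constant on $\cU$. For fixed $(i,s)$, the numbers $(1-1/p)j_i$ allowed by Theorem \ref{thmLocal} therefore form at most $n$ cosets of $\Pi\Z$. Since $\Pi>p-2\geq2n\cdot2n(n+1)$, we can choose $c_{i,s}\in[0,\Pi)$ at distance greater than $2n(n+1)$ from all of them. Whenever the partial slopes are defined, we define the \emph{label} $\bm=(m_{i,s})$ by
\begin{equation} \label{eqLabel}
m_{i,s}\coloneqq\left\lfloor\frac{\slp_{i,s}/h-c_{i,s}}{\Pi}\right\rfloor.
\end{equation}

\begin{thm} \label{thmXtri}
The partial slopes are defined at every point of $Z\coloneqq\omega^{-1}(\cU)\subset\Xtri$. The subsets $Z_\bm$ of points of label $\bm$ are open and closed, and they form an admissible covering of $Z$. On $Z_\bm$, we have
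\[
0<\frac{v(\delta_i(p))}{\Pi h}-\sum_sm_{i,s}<2f.
\]
\end{thm}

\begin{proof}
The ratios $\delta_i/\delta_j$ are not algebraic, so the points of $Z\cap\Utri$ are strictly trianguline in the sense of \cite{kpx}. By \cite[Corollary 6.3.10]{kpx}, there is a proper birational morphism $Z'\to Z$ with the following property: the universal $(\varphi,\Gamma)$-module over $Z'$ has a filtration whose $i$-th graded piece embeds in a twist of $\cR_{Z',K}(\delta_i)$ by a line bundle, with cokernel locally killed by a power of $t$.

Let $\Sp A\subset Z'$ be a connected affinoid on which these line bundles are trivial. After inverting $t$, we get a filtration by direct summands with graded pieces $\cR_{A,K}(\delta_i)[1/t]$. So the partial slopes are defined at every point of $\Sp A$, and the $\iota_{i,s}$ are specialisations of sections of $t^{-N}\Drig(r_i)$ over $A$, for some $N$. Moreover there are sections $\iota_{i,s}^*$ of $t^{-N}\Drig(r_i)^\vee$, not necessarily invariant, with $\langle\iota_{i,s},\iota_{i,s}^*\rangle=1$.

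We claim that the partial slopes extend to continuous functions on the Berkovich spectrum $\mathcal B$ of $A$. The depth $h$ is continuous on $\mathcal B$, with values in a compact subset of $(0,1)$. For every $k$ we have
\[
V_h(\iota_{i,s})-V_{h/p}(\iota_{i,s})=V_{h/p^k}(\iota_{i,s+k})-V_{h/p^{k+1}}(\iota_{i,s+k}).
\]
So it is enough to show that $V_x(\iota_{i,s}(z))$ is continuous in $(z,x)\in\mathcal B\times J$, for every closed interval $J$ close to $0$. By \cite[\S4.2]{bc}, the coordinates of $t^N\iota_{i,s}$ in the basis of $r_i$ lie in $A\widehat\otimes_{\Q_p}\Bt^J$, compatibly with specialisation.

For $b\in A\widehat\otimes_{\Q_p}\Bt^J$, the norm $|b(z)|_x\coloneqq p^{-v_x(b(z))}$ is continuous in $(z,x)$. Indeed, by uniform approximation we may assume that $b=\sum a_j\otimes b_j$ is a finite sum. On the $\Q_p$-span of the $b_j$, whose unit sphere is compact, the norms $|\cdot|_x$ vary continuously with $x$. For fixed $x$ we may choose the $b_j$ orthogonal, and then $|b(z)|_x=\max_j|a_j(z)||b_j|_x$ is continuous in $z$. Finally, $V_x(\iota_{i,s}(z))\leq-V_x(\iota_{i,s}^*(z))$ is bounded above, so the norm of $\iota_{i,s}$ does not vanish. This proves the claim.

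The classical points lying above $\Utri$ are dense in $\mathcal B$. At these points, Theorem \ref{thmLocal} shows that $\slp_{i,s}/h$ stays at a distance from $c_{i,s}+\Pi\Z$ which is bounded below by a positive constant. By continuity this holds on all of $\mathcal B$. As $\mathcal B$ is connected, the label is constant on $\Sp A$.

Thus $Z'$ is the disjoint union of the open and closed subspaces $Z'_\bm$ of given label. By uniqueness of the filtration of $\Drig(r)[1/t]$, the label of a point of $Z'$ depends only on its image in $Z$. Since $Z'\to Z$ is proper and surjective, the images $Z_\bm$ of the $Z'_\bm$ are disjoint Zariski-closed subsets which cover $Z$, and each affinoid of $Z$ meets only finitely many of them. This gives the decomposition. The last assertion follows from \eqref{eqSumSlopes} and \eqref{eqLabel}.
\end{proof}

\subsection{Eigenvarieties} \label{ssecEigen}

We use the global setting of \cite[\S3.1]{bhs2}. Thus $F/F^+$ is a CM extension, and $G$ is a unitary group in $n$ variables over $F^+$ which is compact at infinity and isomorphic to $\GL_n$ over $F$. Each $\p\mid p$ splits in $F$; we choose a place of $F$ above it, and we assume that $F^+_\p/\Q_p$ is unramified. We fix a sufficiently small tame level, and an absolutely irreducible automorphic representation $\bar\rho\colon\G_F\to\GL_n(k_L)$. We need neither adequacy nor patching.

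Let $Y$ be the corresponding eigenvariety, and let $\cM$ be the coherent sheaf of finite slope overconvergent forms, whose support is $Y$. We write the points of $Y$ as $(\rho,\ud)$, where $\ud=(\delta_{\p,i})$ is normalised as a trianguline parameter. Let $\omega\colon Y\to\cW\coloneqq\prod_\p\cW^n_{F^+_\p}$ be the weight morphism, and put $u\coloneqq\prod_{\p,i}\delta_{\p,i}(p)^{n+1-i}$. For $y\in Y$, let $\mult(y)$ be the dimension of the generalised eigenspace of $y$ in the overconvergent forms of weight $\omega(y)$, and set $\mult(y)\coloneqq0$ if $y\notin Y$. We use the following known facts.

\begin{enumerate}[label=(E\arabic*)]
\item Once a basis of the universal deformation of $\bar\rho$ is chosen, restriction to the decomposition groups gives a morphism $Y\to\prod_\p X^\square_{\mathrm{tri}}(\bar\rho_\p)$ which preserves $\ud$ \cite[\S3.1]{bhs2}.
\item The morphism $(\omega,u)\colon Y\to\cW\times\mathbb G_m$ is finite, and $\cM$ is flat over $\cW$. The space $Y$ is equidimensional of dimension $\dim\cW$, and each of its irreducible components has Zariski-open image in $\cW$ \cite[\S6]{chenevier}, \cite{buzzard}, \cite{loeffler}.
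\item Let $\bk=(k_{\tau,1}>\dots>k_{\tau,n})_{\tau\colon F^+\to L}$ be integers, let $z^\bk$ be the associated algebraic character, and let $\ud_{\mathrm{sm}}$ be a smooth character. Then
\[
\sum_{w}(-1)^{\mathrm{lg}(w)}\mult(\rho,z^{w(\bk)}\ud_{\mathrm{sm}})=\mult^{\mathrm{cl}}(\rho,z^\bk\ud_{\mathrm{sm}}),
\]
where $w$ runs through $\prod_\tau\mathcal S_n$ and $\mult^{\mathrm{cl}}$ is the dimension of the generalised eigenspace in classical forms. This is the Euler characteristic of the locally analytic BGG resolution of Jones \cite{jones}.
\end{enumerate}

Let $\cU=\prod_\p\cU_\p$ be a connected component of $\prod_\p\cH_{F^+_\p}$. By (E1), each point of $\omega^{-1}(\cU)$ has a label $\bm=(m_{\p,i,s})$. Let $Y_\bm$ be the set of points of label $\bm$.

\begin{thm} \label{thmEigen}
The space $\omega^{-1}(\cU)$ is the disjoint union of the open and closed subspaces $Y_\bm$, and the inequalities of Theorem \ref{thmIntroMain}\emph{(2)} hold on $Y_\bm$. Each $Y_\bm$ is finite over $\cU$, and each of its irreducible components surjects onto $\cU$. The sheaf $\omega_*(\cM|_{Y_\bm})$ is locally free of constant rank $d_\bm$.
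\end{thm}

\begin{proof}
The first sentence follows from Theorem \ref{thmXtri} and (E1). In particular $v(u)$ is bounded above and below on $Y_\bm$. Let $\Sp A\subset\cU$ be an affinoid. By (E2), the part of $Y_\bm$ above $\Sp A$ is finite over its image in $\Sp A\times\mathbb G_m$, and this image is Zariski-closed. The image is contained in the product of $\Sp A$ with a closed annulus. So it is affinoid, and it is also closed in $\Sp A\times\mathbb P^1$. Being affinoid and proper over $\Sp A$, it is finite over $\Sp A$. Hence $Y_\bm\to\cU$ is finite. The remaining assertions follow from (E2), because $\cU$ is smooth and connected.
\end{proof}

\begin{rem}
The decomposition and the finiteness only use (E1) and the finiteness of $(\omega,u)$. They therefore hold, for unramified $p\geq53$, on the $\bar\rho$-part of the eigenvariety \cite{buzzard} of a totally definite quaternion algebra over $F^+$ split at $p$, with $\bar\rho$ absolutely irreducible. This is the case of Hilbert modular forms, with no splitting assumption on $p$.
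\end{rem}

For each $m\geq1$, the region $\cU$ contains a weight $\kappa_m$ of finite order with $h_\p=1/((p-1)p^{m-1})$ for all $\p$. Indeed, since $n\leq p$, we can choose $c_1,\dots,c_n\in\Z$ distinct modulo $p$. We let the $i$-th character at $\p$ send $a\in1+p\cO_{F^+_\p}$ to $\zeta^{c_i\mathrm{Tr}(\log a)/p}$, with $\zeta$ a primitive $p^m$-th root of unity, and we adjust the tame part. Multiplying a weight by an algebraic character does not change the depths.

\begin{cor} \label{corClassical}
Let $\bk$ be as in \emph{(E3)}. Every irreducible component of $Y$ contains a sequence of classical points of Hodge-Tate weights $\bk$ along which all the $v(\delta_{\p,i}(p))$ tend to $0$.
\end{cor}

\begin{proof}
By (E2), the given component meets $\omega^{-1}(\cU)$ for some $\cU$. So it contains an irreducible component of some $Y_\bm$, which surjects onto $\cU$. Choose points $(\rho,z^\bk\ud_{\mathrm{sm}})$ on it whose weights are $z^\bk$ times characters of finite order, with depths tending to $0$. By Theorem \ref{thmEigen}, their slopes tend to $0$. Once all the sums in \eqref{eqPositive} are less than $1$, the companion point $(\rho,z^{w(\bk)}\ud_{\mathrm{sm}})$ violates \eqref{eqPositive} for each $w\neq1$, so it does not lie on $Y$. Then (E3) shows that our points are classical.
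\end{proof}

\subsection{The degrees of the pieces}

We finally compute the $d_\bm$ by following the labels of companion points. In rank two, a similar comparison of weights underlies the arithmetic progressions of \cite{lwx} and \cite{bp}.

\begin{lem} \label{lemShift}
In the setting of \S\ref{ssecSlopes}, assume that $h=1/(p-1)$. Multiplying $\delta_i$ by the algebraic character $\tau_\sigma^{q-1}$ adds $\Pi hp^e$ to $\slp_{i,\sigma+e}$ for $1\leq e\leq f$, and does not change the other partial slopes.
\end{lem}

\begin{proof}
Up to a unitary unramified twist, $N_\sigma$ is the module of $(\tau_\sigma^\circ)^{-1}$. So multiplying $\delta_i$ by $\tau_\sigma$ does not change $\iota_{i',s}$ for $i'<i$, and tensors it with the period $\lambda_{s-\sigma}e_s$ of $N_\sigma$ for $i'\geq i$.

By (V1) and (V3), we have $V_x(e_s^{\pm1})=\pm\alpha_{s-\sigma}x$ for $x\leq h$. Also $v_x(\varphi^m(Q/p))=\min(0,p^m(p-1)x-1)$. On $[h/p,h]$, this is $(p-1)x-1$ for $m=0$ and $0$ for $m\geq1$. Hence $\slp_{i,s}$ increases by
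\[
(1-1/p)h\big(\alpha_{s-\sigma}+(p-1)[s=\sigma]\big).
\]
For $s=\sigma+e$ with $1\leq e\leq f$, this is $\Pi hp^e/(q-1)$.
\end{proof}

\begin{thm} \label{thmDegrees}
Let $\bk$ be given by $k_{\tau,i}\coloneqq(p^{f_\p}-1)(n-i)$ for $\tau$ above $\p$. Put
\[
P(\sT)\coloneqq\sum_y\mult^{\mathrm{cl}}(y)\,\sT^{\bm(y)},
\]
where $y$ runs through the finitely many classical points of weight $z^\bk\kappa_1$ and $\bm(y)$ is the label of $y$. Then the formula of Theorem \ref{thmIntroMain}\emph{(3)} holds.
\end{thm}

\begin{proof}
Put $\Phi(\sT)\coloneqq\sum_\bm d_\bm\sT^\bm$. For every $w$, the weight $z^{w(\bk)}\kappa_1$ lies in $\cU$, because the exponents are divisible by $p^{f_\p}-1$. By Theorem \ref{thmEigen}, the series $\Phi$ is therefore the sum of $\mult(y)\sT^{\bm(y)}$ over the points $y$ of this weight.

Let $y=(\rho,z^{w(\bk)}\ud_{\mathrm{sm}})$ be such a point. The pair $(\rho,z^\bk\ud_{\mathrm{sm}})$ has the same filtrations after inverting $t$, so \eqref{eqLabel} gives it a label as well. By Lemma \ref{lemShift}, this label is $\bm(y)+\bm_w$, where
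\[
\sT^{\bm_w}=\prod_\p\prod_{\sigma\in\Z/f_\p}\prod_{i=1}^n\Big(\prod_{e=1}^{f_\p}\sT_{\p,i,\sigma+e}^{\,p^e}\Big)^{w_{\p,\sigma}^{-1}(i)-i}.
\]
Multiply (E3) by the monomial attached to this label, and sum over all $(\rho,\ud_{\mathrm{sm}})$ such that $\ud_{\mathrm{sm}}$ restricts to $\kappa_1$. We obtain
\[
\Big(\sum_w(-1)^{\mathrm{lg}(w)}\sT^{\bm_w}\Big)\Phi(\sT)=P(\sT).
\]
By the Weyl denominator formula, the first factor is
\[
\prod_\p\prod_{\sigma}\prod_{i<j}\Bigg(1-\prod_{e=1}^{f_\p}\Big(\frac{\sT_{\p,i,\sigma+e}}{\sT_{\p,j,\sigma+e}}\Big)^{p^e}\Bigg).
\]

It remains to justify the division. Give $\sT_{\p,i,s}$ the degree $n+1-i$. At our weights, the degree of $\sT^{\bm(y)}$ differs from $(p-1)v(u(y))/\Pi$ by a bounded amount. By (E2) and \eqref{eqPositive}, a fibre of $\omega$ has only finitely many points with $v(u)$ below a given bound. So $\Phi$ has only finitely many terms of degree below a given bound. The monomials in the product have positive degree, so each factor can be inverted by a geometric series.
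\end{proof}

\begin{rem}
If $\omega^{-1}(\cU)$ is nonempty, then $P\neq0$, so infinitely many pieces are nonempty. Counting lattice points in a simplex also gives a Weyl law. At a weight of $\cU$ where all the depths equal $h$, the number of eigenforms with $v(u)\leq B$, counted with multiplicity, is equivalent to
\[
c\,(B/h)^{[F^+:\Q]n(n-1)/2}\qquad\text{as }B/h\to\infty,
\]
uniformly in the weight, where $c>0$ depends only on $Y$ and $\cU$. Over the halo, this replaces the upper and lower bounds of \cite{ye} by an asymptotic formula.
\end{rem}

\end{document}
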